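\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}
\newcommand{\Ch}{\widehat{\mathbf C}}
\newcommand{\D}{\mathbf D}
\newcommand{\Db}{\overline{\mathbf D}}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CI}{\mathcal I}
\newcommand{\CS}{\mathcal S}
\newcommand{\CH}{\mathcal H}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Koebe uniformization of conformal loop ensembles:\\ the round carpet is determined}
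\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The carpet of a conformal loop ensemble $\CLE_\kappa$, $\kappa\in(8/3,4]$, has infinitely many holes. By Koebe's theorem, any finite number of them can be made round by a conformal map. We show that as the holes are exhausted, in any order, these maps a.s.\ converge uniformly on the carpet. The limit is a homeomorphism onto a round Sierpi\'nski carpet of zero area. Earlier work gave subsequential limits of the inverse maps and left open whether they are injective and whether they are unique.

Thus a CLE carpet has a canonical round model, defined up to M\"obius transformation. We also characterize the uniformizing map by a length inequality, and we show that a quasiconformal map between two CLE carpets acts on their round models as a M\"obius transformation.
\end{abstract}

\tableofcontents

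\section{Introduction}

\subsection{Overview}

For $\kappa\in(8/3,4]$, the conformal loop ensemble $\CLE_\kappa$ is a conformally invariant random family of disjoint, non-nested simple loops in the unit disk $\D$ \cite{SW}. Deleting the interiors of the loops from $\Db$ leaves the \emph{CLE carpet}. It is the known or conjectured scaling limit of a cluster in several critical lattice models.

A carpet has no interior, so it has no conformal structure in the usual sense. There is still a natural candidate for its uniformization. If we fill in all but finitely many holes, we obtain a finitely connected domain, which can be mapped conformally onto a domain bounded by circles. One would like to let the number of holes tend to infinity. The difficulty is that each new hole moves all of the earlier circles. Moreover, the usual tool for identifying a limit of conformal maps is unavailable, since no Sierpi\'nski carpet is conformally removable \cite{N1}.

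Miller and Sheffield \cite{MS} faced a similar obstacle when they showed that the Brownian map determines its conformal embedding. Their method, which goes back to \cite{DMS}, compares two candidate embeddings by adding up the influence of many small pieces. By an argument which also sums over small pieces, we prove that the limit above exists and is a homeomorphism.

\subsection{Results from previous papers}
\label{sec:previous}

In this paper a \emph{carpet} is a set $S=\Db\setminus\bigcup_{j\geq1}\inte K_j$. Here the \emph{holes} $K_1,K_2,\ldots$ are disjoint closed Jordan regions in $\D$, their union is dense in $\D$, and $d_j:=\diam K_j\to0$. We put $K_0=\Ch\setminus\D$. The carpet is \emph{round} if every hole is a Euclidean disk.

For a finite set $J\subseteq\N$, let $\Omega_J=\D\setminus\bigcup_{j\in J}K_j$. Koebe's theorem gives a conformal map $\varphi_J$ from $\Omega_J$ onto $\D$ minus finitely many disjoint closed disks, taking $\partial\D$ to $\partial\D$. It extends to a homeomorphism of the closures. It is unique once we require it to fix the three cube roots of unity. We call these maps the \emph{Koebe maps} of $S$.

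He and Schramm \cite{HS} extended Koebe's theorem, with uniqueness, to countably connected domains. A proof of existence for arbitrary domains has recently been announced \cite{O}. These results concern open sets. For carpets, Bonk \cite{B} constructed a quasisymmetric map onto a round carpet when the holes are bounded by uniformly relatively separated uniform quasicircles. For carpets of zero area, this map is unique up to M\"obius transformation by \cite{BKM}. CLE loops are not quasicircles, so that theory does not apply.

The closest earlier work is by Ntalampekos \cite{N2}. Assuming only that $\sum_j d_j^2<\infty$, he obtained a continuous monotone map from a disk packing onto $S$ as a subsequential limit of inverse Koebe maps. The limit satisfies a transboundary upper gradient inequality. As reported there, Rohde and Werness had shown that CLE satisfies this summability condition and had asked whether it can be uniformized. The questions of whether the limit is a homeomorphism and whether it is unique are left open in \cite{N2}.

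The next definition is modeled on the maps of \cite{N2}, specialized to carpets of zero area. We ask for the inequality only along lines.

\begin{definition}
\label{def:unif}
A \emph{uniformization} of $S$ is a continuous surjection $H\colon\Db\to\Db$ with the following properties.
\begin{enumerate}
\item[(U1)] The preimage of each point is connected, and $H(\partial\D)=\partial\D$.
\item[(U2)] There are disjoint closed disks $D_j\subseteq\D$ such that $H(D_j)=K_j$ and $H^{-1}(\inte K_j)=\inte D_j$ for all $j\geq1$.
\item[(U3)] There is $\Lambda<\infty$ such that, on almost every horizontal line and almost every vertical line, every segment $[a,b]\subseteq\Db$ satisfies
\[ |H(a)-H(b)|\leq\Lambda\sum_{j\geq 1:\,D_j\cap[a,b]\neq\emptyset}d_j .\]
\end{enumerate}
\end{definition}

\subsection{Main results of the current paper}

\begin{theorem}
\label{thm:main}
Let $S$ be the carpet of a $\CLE_\kappa$ in $\D$, with $\kappa\in(8/3,4]$. Almost surely, there is a homeomorphism $\Phi$ from $S$ onto a round carpet of zero area such that the following hold.
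\begin{enumerate}
\item[(i)] Let $(J_n)$ be any sequence of finite sets such that each $j\in\N$ belongs to $J_n$ for all large $n$. Then $\varphi_{J_n}\to\Phi$ uniformly on $S$.
\item[(ii)] The map $\Phi^{-1}$ extends to a uniformization of $S$. Every uniformization $H$ of $S$ is injective on $P=H^{-1}(S)$, and $(H|_P)^{-1}=T\circ\Phi$ for a M\"obius or anti-M\"obius automorphism $T$ of $\D$.
\end{enumerate}
\end{theorem}

We call $\Phi(S)$ the \emph{round model} of $S$. Part (i) carries over to CLE in any Jordan domain by conformal invariance. Our second theorem says that the round model is also a quasiconformal invariant.

\begin{theorem}
\label{thm:qc}
Let $S$ and $\wt S$ be CLE carpets in $\D$ with parameters in $(8/3,4]$, coupled in any way. Let $\Phi,\wt\Phi$ be as in Theorem~\ref{thm:main}. Almost surely, for every quasiconformal homeomorphism $f$ of $\C$ with $f(\wt S)=S$, the map $\Phi\circ f\circ\wt\Phi^{-1}$ is the restriction of a M\"obius transformation.

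In particular, a quasiconformal homeomorphism of $\C$ which preserves $S$ and fixes three points of $\partial\D$ fixes every point of $S$.
\end{theorem}

The last assertion is a CLE counterpart of rigidity results of Bonk and Merenkov \cite{BM} for carpets with uniform geometry. We make no claim about the law of the round model.

\subsection{Proof strategy}

In \cite{MS}, the region on which two embeddings might disagree is covered by small sets. Changing the surface inside a set of diameter $r$ moves the embedding by $O(r^2)$. Since the sets fill a positive area, the sum of these influences is not small, and the Efron--Stein inequality is used to gain cancellation.

We also charge each piece the square of its diameter, but there are two differences. First, the distortion bound of \cite{MS} does not apply to circle domains, and we measure influence differently. We count the fixed points of the map between two candidate round models after translating one of them. A piece whose two images have diameter at most $r$ can contain a fixed point only for a set of translations of area $O(r^2)$. Second, we show that the sum of squared diameters can itself be made small. No cancellation is then needed, and the argument applies to each sample separately.

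The proof rests on four statements. Call a scale \emph{regular} at $x$ if the holes seen at that scale near $x$ have a bounded sum of squared relative diameters.

\begin{lemma}
\label{lem:intro1}
Almost surely, at every point of a CLE carpet, at least half of the scales are regular.
\end{lemma}

The precise statement is Proposition~\ref{prop:tame}. This is the only probabilistic step. It has to hold at every point, because a uniformization could magnify an exceptional set. The other three statements are deterministic and apply to the \emph{tame} carpets of Definition~\ref{def:tame}.

\begin{lemma}
\label{lem:intro2}
The inverse Koebe maps have subsequential limits which are uniformizations.
\end{lemma}

This is Proposition~\ref{prop:limits}. It is essentially contained in \cite{N2} and uses Schramm's transboundary length--area method \cite{S}. We include a proof because the case of zero area is short.

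\begin{lemma}
\label{lem:intro3}
Every uniformization is injective on the preimage of the carpet. The map between any two of the resulting round carpets has a graph of zero two-dimensional Hausdorff measure.
\end{lemma}

This is the main step. It follows from Propositions~\ref{prop:injective} and~\ref{prop:null}.

\begin{lemma}
\label{lem:intro4}
A homeomorphism between round carpets which matches their circles and has such a graph is M\"obius or anti-M\"obius.
\end{lemma}

This is Theorem~\ref{thm:rigid}. Its proof uses the fixed point index of He and Schramm \cite{HS}.

\subsection{Outline}

Section~\ref{sec:prelim} collects definitions and the results that we cite. Section~\ref{sec:main} proves Lemmas~\ref{lem:intro1}--\ref{lem:intro3} and deduces the two theorems. Appendix~\ref{app:rigid} proves Lemma~\ref{lem:intro4}.

\section{Preliminaries}
\label{sec:prelim}

We write $|E|$ for the area of $E$ and $\CH^p$ for $p$-dimensional Hausdorff measure. The open disk with center $x$ and radius $r$ is $B(x,r)$. We set $A(x;s,t)=\{z:s\leq|z-x|\leq t\}$ and $r_k=16^{-k}$.

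\subsection{Tame carpets}
\label{sec:tame}

Let $S$ be a carpet and $M\geq1$. For $x\in S$ and $r>0$, we say that $(x,r)$ is \emph{$M$-regular} if
\begin{equation}
\label{eq:regular}
\sum_{j\geq1:\,K_j\cap A(x;r,2r)\neq\emptyset}\min(d_j,r)^2\leq Mr^2 .
\end{equation}

\begin{definition}
\label{def:tame}
A carpet $S$ is \emph{tame} if $|S|=0$, $\sum_jd_j^2<\infty$, and there is $M\geq1$ with the following property. For every $x\in S$ and all large $n$, the pair $(x,r_k)$ is $M$-regular for at least half of the indices $k\in\{1,\ldots,n\}$.
\end{definition}

For a tame carpet we fix such an $M$ and simply say \emph{regular}. A point of $S$ is \emph{buried} if it lies in no $K_j$, $j\geq0$. The set of buried points is denoted by $S^\circ$.

We attach some notation to a regular pair $(x,r)$. A hole which meets $A(x;r,2r)$ is \emph{short} if $d_j\leq r/2$, and \emph{long} otherwise. Let $\CS(x,r)$ be the set of indices of the short holes. These holes lie in $B(x,3r)$.

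By \eqref{eq:regular} there are at most $4M$ long holes. For each of them, $\{|z-x|:z\in K_j\}$ is an interval. We can therefore choose $[t,t']\subseteq[r,2r]$ of length $r/(10M)$ containing no endpoint of any of these intervals. Write $t=t(x,r)$, and let $\CI(x,r)$ be the set of indices of the long holes which meet $A(x;t,t')$. Each of them meets $\partial B(x,t)$, and none contains $x$ in its interior. Hence
\begin{equation}
\label{eq:long}
\#\CI(x,r)\leq4M,\qquad \partial K_j\cap\ol B(x,t)\neq\emptyset\quad\text{for all }j\in\CI(x,r).
\end{equation}

\subsection{Brownian loop soups}

Let $\mu^{\rm loop}$ be the Brownian loop measure on $\C$ \cite{LW}. A \emph{loop soup} $\CL$ in $\D$ is a Poisson point process whose intensity is a constant multiple of $\mu^{\rm loop}$, restricted to loops in $\D$. For open $V\subseteq\D$, the loops contained in $V$ form a loop soup $\CL_V$ in $V$.

A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. Two loops are in the same \emph{cluster} if a chain joins them. The \emph{filling} of a compact set is the complement of the unbounded component of its complement. The \emph{outer boundary} is the boundary of the filling. By the \emph{holes} of a soup we mean the fillings of the closures of its outermost clusters.

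We use the following results of Sheffield and Werner.

\begin{theorem}[\cite{SW}]
\label{thm:SW}
For each $\kappa\in(8/3,4]$, the intensity can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] In a bounded Jordan domain, the holes of the soup are a.s.\ disjoint closed Jordan regions in the domain, with diameters tending to zero. Their boundaries form a $\CLE_\kappa$. Every loop of the soup lies in a hole, and each fixed point of the domain is a.s.\ interior to a hole.
\item[(b)] For the soup in a square and any $\epsilon>0$, the largest number of pairwise disjoint chains of diameter greater than $\epsilon$ has finite mean.
\end{enumerate}
\end{theorem}

Part (b) follows by a finite covering from the exponential tail bound in \cite[Section~9]{SW} for the number of disjoint chains crossing an annulus.

If $V\subseteq V'$ are Jordan domains, then every hole of $\CL_V$ lies in a hole of $\CL_{V'}$. It follows that a hole of $\CL_{V'}$ which is contained in $V$ is also a hole of $\CL_V$.

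We also need a quantitative form of the thinness property studied by Nacu and Werner \cite{NW}.

\begin{lemma}
\label{lem:thin}
There are $C,\alpha>0$ such that for $0<\epsilon\leq600R$,
\[ \mu^{\rm loop}\{\ell:\diam\ell>R\text{ and the outer boundary of $\ell$ meets }B(0,\epsilon)\}\leq C(\epsilon/R)^\alpha .\]
\end{lemma}

\begin{proof}
By translation invariance and a finite covering, we may assume $\epsilon\leq R/4$. Root each loop at its point of largest modulus $ue^{i\theta}$, and note that $u>R/2$. This expresses $\mu^{\rm loop}$, up to a constant, as the integral against $u\,du\,d\theta$ of the Brownian bubble measure in $B(0,u)$ rooted at $ue^{i\theta}$ \cite{LW}. The bubbles which reach $B(0,u/2)$ have mass $O(u^{-2})$.

After it first reaches $\ol B(0,\epsilon)$, a bubble evolves as Brownian motion conditioned to exit $B(0,u)$ at the root. Let $m\geq1$ with $2^{m+1}\epsilon\leq u/2$. Consider its subsequent passage from radius $2^m\epsilon$ to radius $2^{m+1}\epsilon$. By Harnack's inequality and scaling, this passage separates $B(0,\epsilon)$ from $\infty$ with conditional probability bounded below by a universal constant. In that case the outer boundary misses $B(0,\epsilon)$. So for some $\alpha>0$, the measure in question is at most a constant times $\int_{R/2}^\infty(\epsilon/u)^\alpha u^{-1}\,du$.
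\end{proof}

\subsection{Diameter and index estimates}

Suppose that a connected set $E\subseteq\C$ is covered by sets $E_0,E_1,\ldots$. Projecting onto lines shows that
\begin{equation}
\label{eq:project}
\diam E\leq\CH^1(E_0)+\sum_{m\geq1}\diam E_m .
\end{equation}

Let $B,B'\subseteq\C$ be closed disks, and let $g\colon\partial B\to\partial B'$ be an orientation preserving homeomorphism with no fixed point. The \emph{index} of $g$ is the winding number of $g(z)-z$ about $0$ as $z$ runs counterclockwise around $\partial B$.

\begin{lemma}[Circle index lemma \cite{HS}]
\label{lem:index}
The index of $g$ is nonnegative. It equals $1$ if one of $B,B'$ contains the other.
\end{lemma}

\section{CLE carpets determine their round model}
\label{sec:main}

Section~\ref{sec:regular} shows that CLE carpets are tame. From Section~\ref{sec:limits} onward, $S$ is a fixed tame carpet and there is no randomness.

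\subsection{Regular scales}
\label{sec:regular}

Let $\CL$ be as in Theorem~\ref{thm:SW}. For convex open $V\subseteq\D$, let $Z(V)$ be the sum of the squared diameters of the holes of $\CL_V$.

\begin{lemma}
\label{lem:Z}
There is $C<\infty$ such that $\E[Z(Q\cap\D)]\leq Cs^2$ for every open square $Q$ of side $s$.
\end{lemma}

\begin{proof}
Put $V=Q\cap\D$ and $\epsilon=2^{-m}s$, with $m\geq0$. A hole of $\CL_V$ with diameter in $(\epsilon,2\epsilon]$ lies in an open square $W$ of side $4\epsilon$ with corners in $\epsilon\Z^2$. The number of such holes in $W$ is at most the largest number $n_W$ of disjoint chains of diameter greater than $\epsilon$ in $\CL_{W\cap V}$. By Theorem~\ref{thm:SW}(b), monotonicity and scaling, $\E[n_W]$ is bounded by a constant.

There is no such hole in $W$ if some loop of $\CL_V$ is disjoint from $W$ and separates it from $\infty$. This event is independent of $n_W$. Put $\delta_W=\max(\epsilon,\dist(W,\partial V))$. Each dyadic annulus around $W$ in $V$ contains a separating loop with a fixed positive probability, independently of the others. So the probability that there is no separating loop is $O((\epsilon/\delta_W)^\beta)$, for some $\beta\in(0,1)$.

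Since $V$ is convex, for $\delta\in[\epsilon,s]$ there are $O(s\delta/\epsilon^2)$ squares $W$ meeting $V$ with $\delta_W\leq\delta$. Summing over dyadic $\delta$, the holes with diameter in $(\epsilon,2\epsilon]$ contribute $O(s^2(\epsilon/s)^\beta)$ to $\E[Z(V)]$. Now sum over $m$.
\end{proof}

\begin{proposition}
\label{prop:tame}
For $\kappa\in(8/3,4]$, the $\CLE_\kappa$ carpet $S$ is a.s.\ tame.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:SW}(a) shows that $S$ is a carpet with $|S|=0$. Lemma~\ref{lem:Z} with $Q\supseteq\D$ gives $\sum_jd_j^2<\infty$. It remains to count regular scales.

\emph{Step 1: a local bound.} Fix $w\in\C$ and $k\geq1$, and write $r=r_k$. Let $\mathcal Q$ be the family of open squares of side $r/8$, with corners in $(r/64)\Z^2$, which meet $A(w;r/2,3r)$. Its cardinality is bounded by a constant. Every set of diameter at most $r/16$ which meets $A(w;r/2,3r)$ lies in one of these squares. Put
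\[ Y_k(w)=r^{-2}\sum_{Q\in\mathcal Q}Z(Q\cap\D).\]
Let $N_k(w)$ be the number of loops of $\CL$ with diameter greater than $r/200$ whose outer boundary meets $B(w,3r)$. We claim that if $x\in S$ and $|x-w|\leq r/16$, then the left side of \eqref{eq:regular} is at most
\begin{equation}
\label{eq:local}
\big(2501\,Y_k(w)+N_k(w)\big)r^2 .
\end{equation}

A hole which meets $A(x;r,2r)$ and has $d_j\leq r/16$ is a hole of $\CL_{Q\cap\D}$ for some $Q\in\mathcal Q$. Such holes contribute at most $Y_k(w)r^2$ in total.

Now let $K_j$ meet $A(x;r,2r)$ and have $d_j>r/16$. Since $x\notin\inte K_j$, the annulus is not contained in $\inte K_j$. So it contains a point $z\in\partial K_j$. The cluster which defines $K_j$ contains a chain from $B(z,r/200)$ to the complement of $B(z,r/40)$. Stop this chain at its first loop which leaves $B(z,r/40)$. There are two cases.

If all loops of the chain have diameter at most $r/200$, then the chain has diameter between $r/50$ and $r/16$. It therefore lies in a hole of some $\CL_{Q\cap\D}$, $Q\in\mathcal Q$. That hole has diameter at least $r/50$ and is contained in $K_j$. This case occurs for at most $2500\,Y_k(w)$ indices $j$.

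Otherwise $K_j$ contains a loop $\ell$ of diameter greater than $r/200$ which meets $B(z,r/40)$. The filling of $\ell$ lies in $K_j$, so $z$ is not interior to it. Hence the outer boundary of $\ell$ meets $B(z,r/40)\subseteq B(w,3r)$. This case occurs for at most $N_k(w)$ indices $j$. The bound \eqref{eq:local} follows.

\emph{Step 2: large deviations.} The squares used for $Y_k(w)$ lie in the interior of $A(w;r_k/4,4r_k)$, and these interiors are disjoint for different $k$. So the variables $Y_k(w)$ are independent. Their means are bounded by Lemma~\ref{lem:Z}. By Markov's inequality, for large $M_1$ the probability that $Y_k(w)>M_1$ for at least $n/4$ indices $k\leq n$ is at most $2^n(C/M_1)^{n/4}$.

For a loop $\ell$, let $\sigma(\ell)$ be the number of $k\leq n$ for which $\ell$ satisfies the conditions defining $N_k(w)$. If $\sigma(\ell)\geq m+1$, then for some $k\leq n$ the loop has diameter greater than $r_k/200$ and its outer boundary meets $B(w,3r_{k+m})$. Lemma~\ref{lem:thin} gives
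\[ \mu^{\rm loop}\{\sigma\geq m+1\}\leq Cn16^{-\alpha m}.\]
With $\lambda=\frac\alpha2\log16$, the exponential formula for Poisson processes now yields
\[ \E\Big[\exp\Big(\lambda\sum_{k\leq n}N_k(w)\Big)\Big]\leq e^{Cn}.\]
So the probability that $N_k(w)>M_1$ for at least $n/4$ indices $k\leq n$ is at most $e^{Cn-\lambda M_1n/4}$.

Choose $M_1$ so large that both probabilities are at most $16^{-3n}$. The grid $r_{n+1}\Z^2\cap B(0,2)$ has $O(16^{2n})$ points. By the Borel--Cantelli lemma, a.s.\ for all large $n$ neither event occurs at any point $w$ of this grid. Every $x\in S$ is within $r_n/16$ of a grid point. By \eqref{eq:local}, Definition~\ref{def:tame} holds with $M=2502M_1$.
\end{proof}

\subsection{Subsequential limits}
\label{sec:limits}

Let $(J_n)$ be as in Theorem~\ref{thm:main}(i). Put $\psi_n=\varphi_{J_n}^{-1}$ and $G_n=\varphi_{J_n}(\Omega_{J_n})$. For $j\in J_n$, let $D_j^n=\ol B(c_j^n,\rho_j^n)$ be the disk corresponding to $K_j$. Put $D_0^n=D_0=K_0$.

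Fix homeomorphisms $h_j\colon\Db\to K_j$. We extend $\psi_n$ to a homeomorphism of $\Db$ by setting
\begin{equation}
\label{eq:cone}
\psi_n(c_j^n+s\rho_j^nu)=h_j\big(s\,h_j^{-1}(\psi_n(c_j^n+\rho_j^nu))\big),\qquad s\in[0,1],\ |u|=1,\ j\in J_n .
\end{equation}
Since $|S|=0$, we have
\begin{equation}
\label{eq:energy}
\int_{G_n}|\psi_n'|^2=|\Omega_{J_n}|\to0 .
\end{equation}

\begin{proposition}
\label{prop:limits}
A subsequence of $(\psi_n)$ converges uniformly on $\Db$ to a uniformization of $S$ which fixes the cube roots of unity.
\end{proposition}

\begin{proof}
Pass to a subsequence along which each $D_j^n$ converges to a closed disk or a point $D_j$. The limits have disjoint interiors. Let $y\in\Db$ be interior to none of them. Let $I$ be the set of $j\geq0$ such that $D_j$ contains $y$ and is not a point. Then $\#I\leq2$.

\emph{Step 1: circles with short images.} Fix $\delta>0$, and choose $N$ with $\sum_{j>N}d_j^2\leq\delta^2$. Choose $s\in(0,\delta)$ so small that:
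\begin{itemize}
\item $A(y;s,2s)$ misses $D_j$ for all $j\in\{0,\ldots,N\}\setminus I$;
\item $2s$ is less than the radius of $\partial D_j$ for all $j\in I$.
\end{itemize}
For large $n$ the same is true with $D_j^n$ in place of $D_j$, and $|\Omega_{J_n}|\leq\delta^2$.

A disk $D_j^n$ which meets $A(y;s,2s)$ contains a disk of diameter $\min(2\rho_j^n,s)$ lying in $\ol B(y,3s)$. Comparing areas, the sum of $\min(2\rho_j^n,s)^2$ over such disks is at most $36s^2$. By the Cauchy--Schwarz inequality and \eqref{eq:energy},
\[ \int_s^{2s}\bigg(\int_{\partial B(y,t)\cap G_n}|\psi_n'|+\sum_{\substack{j\in J_n,\ j>N\\ D_j^n\cap\partial B(y,t)\neq\emptyset}}d_j\bigg)dt\leq(\sqrt{3\pi}+6)s\delta\leq10s\delta .\]
By \eqref{eq:project}, there is therefore $t_n\in[s,2s]$ with the following property. If $\gamma\subseteq\Db$ is an arc of $\partial B(y,t_n)$, or the whole circle, and $\gamma$ meets $\bigcup_{j\in I}D_j^n$ at most at its endpoints, then $\diam\psi_n(\gamma)\leq10\delta$.

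\emph{Step 2: equicontinuity.} Suppose that $I=\{i,i'\}$ has two elements. For large $n$, some arc as above joins $D_i^n$ to $D_{i'}^n$. Thus $\dist(K_i,K_{i'})\leq10\delta$, which is false for small $\delta$. Hence $\#I\leq1$.

If $I=\emptyset$, then $\psi_n(\partial B(y,t_n))$ is a Jordan curve of diameter at most $10\delta$. So $\diam\psi_n(B(y,s))\leq10\delta$.

Suppose that $I=\{i\}$. The image of the arc $\partial B(y,t_n)\setminus D_i^n$ is a crosscut of the Jordan domain $\Ch\setminus K_i$, of diameter at most $10\delta$. One of its two sides has diameter at most $\omega_i(\delta)$, where $\omega_i$ depends only on $K_i$ and $\omega_i(\delta)\to0$ as $\delta\to0$. One side is $\psi_n(B(y,t_n)\setminus D_i^n)$. For small $\delta$, the closure of the other side contains two cube roots of unity, so it is not the small side. Hence
\[ \diam\psi_n\big(B(y,s)\setminus\inte D_i^n\big)\leq\omega_i(\delta).\]

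If some $D_j$ were a point, these bounds at that point would give $d_j=0$. So no $D_j$ is a point. Since $\#I\leq1$ at every $y$, the sets $D_j$, $j\geq0$, are disjoint. The bounds also show that for each $j\geq 1$ the boundary maps $u\mapsto\psi_n(c_j^n+\rho_j^nu)$ are equicontinuous. Together with \eqref{eq:cone}, they give equicontinuity of $(\psi_n)$ at every point of $\Db$. Let $H$ be the uniform limit of a further subsequence.

\emph{Step 3: the limit is a uniformization.} A uniform limit of homeomorphisms of $\Db$ is surjective, has connected point preimages, and maps $\partial\D$ onto itself. This gives (U1).

Clearly $H(D_j)=K_j$. By \eqref{eq:cone}, we have $|h_j^{-1}(\psi_n(y))|=|y-c_j^n|/\rho_j^n$ whenever $\psi_n(y)\in K_j$. It follows that $H(y)\in\inte K_j$ exactly when $y\in\inte D_j$. This gives (U2).

For a horizontal line $L$, put
\[ e_{n,N}(L)=\int_{L\cap G_n}|\psi_n'|+\sum_{j\in J_n,\ j>N,\ D_j^n\cap L\neq\emptyset}d_j .\]
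Since $\sum_j(\rho_j^n)^2\leq1$, the integral of $e_{n,N}(L)$ over $L$ is at most
\[ (\pi|\Omega_{J_n}|)^{1/2}+2\Big(\sum_{j>N}d_j^2\Big)^{1/2}.\]
By Fatou's lemma, $\liminf_N\liminf_ne_{n,N}(L)=0$ for almost every $L$. For $[a,b]\subseteq L\cap\Db$, the bound \eqref{eq:project} gives
\[ |\psi_n(a)-\psi_n(b)|\leq e_{n,N}(L)+\sum_{1\leq j\leq N:\,D_j^n\cap[a,b]\neq\emptyset}d_j .\]
If $D_j$ misses $[a,b]$, then so does $D_j^n$ for large $n$. Taking limits gives (U3) with $\Lambda=1$. Vertical lines are treated in the same way.
\end{proof}

\subsection{Width estimates and injectivity}

Let $H$ be any uniformization of $S$. Let $\rho_j$ be the radius of $D_j$, so that $\sum_j\rho_j^2\leq1$. Put $P=H^{-1}(S)=\Db\setminus\bigcup_{j\geq1}\inte D_j$. We measure families of parallel lines by Lebesgue outer measure.

Let $(x,r)$ be regular, with $t,t'$ as in Section~\ref{sec:tame}. Call a line \emph{crossing} if it contains a segment $[a,b]\subseteq\Db$ such that
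\[ |H(a)-x|\leq t,\qquad |H(b)-x|\geq t',\qquad [a,b]\cap D_j=\emptyset\ \text{ for all }j\in\CI(x,r).\]

\begin{lemma}
\label{lem:width}
The horizontal crossing lines have measure at most $C\big(\sum_{j\in\CS(x,r)}\rho_j^2\big)^{1/2}$, where $C=20\Lambda M^{3/2}$. The same holds for vertical lines.
\end{lemma}

\begin{proof}
Let $L$ be a crossing line on which (U3) holds. Shorten $[a,b]$ so that its image lies in $A(x;t,t')$ and joins the two boundary circles. Every disk which meets the shortened segment then has its index in $\CS(x,r)$. Hence
\[ \frac r{10M}\leq\Lambda\sum_{j\in\CS(x,r):\,D_j\cap L\neq\emptyset}d_j .\]
The integral of the right side over all horizontal lines is $2\Lambda\sum_{j\in\CS(x,r)}d_j\rho_j$. By \eqref{eq:regular} and Cauchy--Schwarz, this is at most $2\Lambda\sqrt M\,r\big(\sum_{j\in\CS(x,r)}\rho_j^2\big)^{1/2}$. The claim follows from Markov's inequality.
\end{proof}

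\begin{proposition}
\label{prop:injective}
The map $H|_P$ is a homeomorphism from $P$ onto $S$.
\end{proposition}

\begin{proof}
By compactness it suffices to prove injectivity. Suppose that for some $x\in S$ the continuum $E=H^{-1}(x)\subseteq P$ is not a point. Let $i$ be the index with $x\in\partial K_i$, if there is one.

We claim that a family of horizontal or of vertical lines of positive measure has the following property. Each line contains a segment $[a,b]\subseteq\Db$ with $a\in E$ and $b\notin E$, and $(a,b]$ misses $D_i$ if $i\geq1$.

Suppose first that $x\notin\partial\D$. One of the two coordinate projections of $E$ is a nontrivial interval. On a line through $a\in E$, we take $b\in\partial\D$. If $i\geq1$, then $a\notin\inte D_i$, so one of the two choices of $b$ makes $(a,b]$ miss $D_i$.

Now suppose that $x\in\partial\D$ and that the claim fails. Then almost every horizontal or vertical chord of $\Db$ which meets $E$ is contained in $E$. So $E$ contains a chord of positive length, say a horizontal one. Since $E$ is closed, it then contains the vertical diameter, and hence all of $\Db$. This is impossible, so the claim holds.

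After shrinking the family, we may assume that $|H(b)-x|\geq\epsilon$ on every line, for a fixed $\epsilon>0$. Let $(x,r)$ be regular with $2r<\epsilon$. Move $a$ slightly toward $b$. We see that each line of the family is crossing or meets a disk $D_j$ with $j\in\CI(x,r)\setminus\{i\}$. By Lemma~\ref{lem:width}, the family has measure at most
\[ C\Big(\sum_{j\in\CS(x,r)}\rho_j^2\Big)^{1/2}+2\sum_{j\in\CI(x,r)\setminus\{i\}}\rho_j .\]
Let $r\to0$ through regular scales. Every hole other than $K_i$ has positive distance from $x$, and $K_i$ is eventually not short. So the smallest index appearing in these sums tends to infinity. Since $\sum_j\rho_j^2<\infty$ and $\#\CI(x,r)\leq4M$, the bound tends to zero. This is a contradiction.
\end{proof}

We write $\Phi_H=(H|_P)^{-1}$. It maps $\partial K_j$ onto $\partial D_j$ for each $j$. The next definition records the property of $\Phi_H$ that we use to compare uniformizations.

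\begin{definition}
Let $F\colon S\to\C$ be continuous, and put $w_j=\diam F(\partial K_j)$ for $j\geq1$. We call $F$ \emph{controlled} if $\sum_jw_j^2<\infty$ and the following holds for some $C<\infty$ and some finite measure $\mu$ on $\D$ with $\mu(S)=0$. Whenever $x\in S^\circ$, the pair $(x,r)$ is regular, and $\ol B(x,3r)\subseteq\D$, we have
\begin{equation}
\label{eq:control}
\diam F\big(S\cap\ol B(x,t(x,r))\big)\leq C\mu(B(x,3r))^{1/2}+C\sum_{j\in\CI(x,r)}w_j .
\end{equation}
\end{definition}

\begin{lemma}
\label{lem:controlled}
The map $\Phi_H$ is controlled.
\end{lemma}

\begin{proof}
Here $w_j=2\rho_j$. Choose $z_j\in\inte K_j$ and put $\mu=\sum_j\rho_j^2\delta_{z_j}$. By (U1), the set $X=H^{-1}(\ol B(x,t))$ is connected. A line which meets $X$ contains a segment from $X$ to $\partial\D$. So the line is crossing or meets some $D_j$ with $j\in\CI(x,r)$. By Lemma~\ref{lem:width}, each coordinate projection of $X$ is an interval of length at most
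\[ C\mu(B(x,3r))^{1/2}+\sum_{j\in\CI(x,r)}w_j .\qedhere\]
\end{proof}

\subsection{The comparison argument}

We now cover the carpet by pieces whose two images have a small sum of squared diameters. As in the work of Heinonen and Koskela \cite{HK}, an estimate at selected scales around each point turns out to be enough.

\begin{proposition}
\label{prop:null}
If $F_1$ and $F_2$ are controlled and $F=(F_1,F_2)\colon S\to\C^2$, then $\CH^2(F(S^\circ))=0$.
\end{proposition}

\begin{proof}
Let $\nu$ be the sum of Lebesgue measure on $\D$ and the measures associated with $F_1$ and $F_2$. Let $w_j$ be the sum of their weights. Fix $N$ and put $U_N=\D\setminus\bigcup_{j=1}^NK_j$. These sets decrease to $S^\circ$, so $\nu(U_N)\to0$ as $N\to\infty$.

\emph{Step 1: choice of a cover.} Let $x\in S^\circ$. Call $k$ \emph{doubling} if
\[ \nu(B(x,3r_k))\leq16^8\,\nu(B(x,3r_{k+1})).\]
The measure $\nu$ is finite, and $\nu(B(x,3r_{n+1}))\geq c16^{-2n}$ for some $c>0$. So at most $n/4+O(1)$ indices $k\leq n$ fail to be doubling. Since $S$ is tame, infinitely many $k$ are doubling and have $(x,r_k)$ regular. Choose one such that $\ol B(x,3r_k)\subseteq U_N$, and put $r(x)=r_k$.

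By Vitali's covering lemma, there are countably many points $x_m\in S^\circ$ such that the balls $B(x_m,r(x_m))$ cover $S^\circ$ and the balls $B(x_m,r(x_m)/5)$ are disjoint. Put $\nu_m=\nu(B(x_m,3r(x_m)))$. Since $3/16<1/5$, the doubling property gives
\begin{equation}
\label{eq:sum}
\sum_m\nu_m\leq16^8\,\nu(U_N).
\end{equation}

\emph{Step 2: the cost of the cover.} Put $E_m=F\big(S\cap\ol B(x_m,t(x_m,r(x_m)))\big)$. These sets cover $F(S^\circ)$. Below, $C$ does not depend on $m$ or $N$.

Suppose that $w_j\leq\nu_m^{1/2}$ for every $j\in\CI(x_m,r(x_m))$. Then \eqref{eq:control} and \eqref{eq:long} give $\diam E_m\leq C\nu_m^{1/2}$.

Otherwise, let $j\in\CI(x_m,r(x_m))$ maximize $w_j$. Then $\diam E_m\leq Cw_j$, and $E_m$ meets $F(\partial K_j)$ by \eqref{eq:long}. So $E_m$ lies in the closed $Cw_j$-neighborhood $V_j$ of $F(\partial K_j)$, and $\diam V_j\leq(2C+1)w_j$. Moreover $j>N$, because $K_j$ meets $U_N$. Many values of $m$ may lead to the same $j$, but the single set $V_j$ covers all of the corresponding $E_m$.

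Thus $F(S^\circ)$ is covered by the sets $E_m$ of the first kind together with the sets $V_j$, $j>N$. By \eqref{eq:sum}, the sum of their squared diameters is at most a constant times
\[ \nu(U_N)+\sum_{j>N}w_j^2 .\]
This tends to zero as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:tame} we may assume that $S$ is tame. Let $H,H'$ be uniformizations of $S$, with $P=H^{-1}(S)$ and $P'=(H')^{-1}(S)$. Consider the homeomorphism $g=\Phi_{H'}\circ\Phi_H^{-1}\colon P\to P'$.

By Lemma~\ref{lem:controlled} and Proposition~\ref{prop:null}, the graph of $g$ over $\Phi_H(S^\circ)$ is $\CH^2$-null. The rest of $P$ is a countable union of circles, and $g$ maps each of them homeomorphically onto a circle. The graph of such a map has finite length. So the whole graph of $g$ is $\CH^2$-null. Projecting, we get $|P|=|P'|=0$, so $P$ and $P'$ are round carpets. By Theorem~\ref{thm:rigid}, $g$ is the restriction of a M\"obius or anti-M\"obius automorphism of $\D$.

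By Proposition~\ref{prop:limits}, there is a uniformization $H$ fixing the cube roots of unity. By the previous paragraph, $\Phi:=\Phi_H$ is the same for all such $H$. This proves (ii).

Suppose that (i) fails for some $(J_n)$. Along a subsequence there are points $x_n\in S$ with $x_n\to x$ and $\varphi_{J_n}(x_n)\to y\neq\Phi(x)$. By Proposition~\ref{prop:limits}, along a further subsequence $\psi_n$ converges uniformly to a uniformization $H$ with $\Phi_H=\Phi$. Then $H(y)=\lim\psi_n(\varphi_{J_n}(x_n))=x$. So $y=\Phi(x)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
We may assume that both carpets are tame. The map $f$ preserves $\D$, and we label the holes so that $f(\wt K_j)=K_j$. Let $\wt H$ be a uniformization of $\wt S$ extending $\wt\Phi^{-1}$, with disks $\wt D_j$. Then $H=f\circ\wt H$ satisfies (U1) and (U2) for $S$. We check (U3).

A quasiconformal homeomorphism of $\C$ preserves null sets and satisfies $(\diam f(B))^2\leq C|f(B)|$ for all disks $B$. Also $\sum_j(\diam f(\wt K_j))^2=\sum_jd_j^2<\infty$. So $f|_{\wt S}$ is controlled, with $\mu(E)=|f(E)|$. By Proposition~\ref{prop:null}, the set $(\wt\Phi,f)(\wt S^\circ)$ has covers $(E_m)$ with $\sum_m(\diam E_m)^2$ arbitrarily small.

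For a horizontal line $L$, sum $\diam E_m$ over those $m$ for which the first projection of $E_m$ meets $L$. The integral of this sum over $L$ is at most $\sum_m(\diam E_m)^2$. Hence $H(L\cap\wt\Phi(\wt S^\circ))$ has zero length for almost every $L$. For $[a,b]\subseteq L\cap\Db$, the image $H([a,b])$ is covered by this set, by at most two points of $\partial\D$, and by the holes $K_j$ for which $\wt D_j$ meets $[a,b]$. The same holds for vertical lines. So \eqref{eq:project} gives (U3).

By Theorem~\ref{thm:main}(ii), $\wt\Phi\circ f^{-1}=T\circ\Phi$ for a M\"obius or anti-M\"obius map $T$. The maps $f,\Phi,\wt\Phi$ preserve the orientation of $\partial\D$, so $T$ is M\"obius. If $\wt S=S$ and $f$ fixes three points of $\partial\D$, then $T$ has three fixed points and is the identity.
\end{proof}

\appendix

\section{Rigidity of round carpets}
\label{app:rigid}

The device of normalizing two circle configurations so as to force too many fixed points is due to He and Schramm \cite{HS}. Our hypothesis on the graph lets us move all fixed points off the carpet by a small translation.

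\begin{theorem}
\label{thm:rigid}
Let $P,P'$ be round carpets with holes $D_j,D_j'$. Let $g\colon P\to P'$ be a homeomorphism with $g(\partial\D)=\partial\D$ and $g(\partial D_j)=\partial D_j'$ for all $j\geq1$. Suppose that the graph of $g$ is $\CH^2$-null in $\C^2$. Then $g$ is the restriction of a M\"obius or anti-M\"obius automorphism of $\D$.
\end{theorem}

\begin{proof}
After composing with such an automorphism, we may assume that $g$ fixes the cube roots of unity. Extend $g$ radially to each hole and to $D_0=D_0'=\Ch\setminus\D$. The radii $\rho_j,\rho_j'$ of the holes tend to zero, so the extension is a homeomorphism of $\Ch$. It preserves orientation.

Fix distinct $i,j\geq1$. Let $p\in\inte D_i$ and $q\in\inte D_j$ be the two points which are symmetric with respect to both circles, and put $T(z)=(z-p)/(z-q)$. Then $T(D_i)$ and $B=\Ch\setminus T(\inte D_j)$ are closed disks centered at $0$. For $k\neq i,j$, let $\theta_k$ be the radius of $T(D_k)$ divided by the modulus of its center. Define $p',q',\wt T,B',\theta_k'$ in the same way from $P'$.

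\emph{Step 1: $\theta_k=\theta_k'$ for all $k\neq i,j$.} Suppose that this fails for some $k$. Say that two disks are \emph{strictly nested} if one lies in the interior of the other. Multiply $\wt T$ by a complex constant so that $T(D_k)$ and $\wt T(D_k')$ have the same center. Their radii differ, so they are strictly nested. After multiplying $\wt T$ by a further real constant close to $1$, each of the three pairs
\[ \big(T(D_k),\wt T(D_k')\big),\qquad\big(T(D_i),\wt T(D_i')\big),\qquad(B,B')\]
is strictly nested. Here $B'$ is rescaled along with $\wt T$.

Put $G=\wt T\circ g\circ T^{-1}\colon B\to B'$. The set $\{\wt T(g(y))-T(y):y\in P\}$ is a Lipschitz image of the graph of $g|_P$, so it has zero area. Choose $v$ outside this set, so small that the three pairs remain strictly nested when their second members are translated by $-v$.

The continuous function $G(z)-v-z$ has no zero on $T(P)$. By compactness, its zeros in $B$ lie in the interiors of finitely many of the disks $T(D_l)$, $l\neq j$. Add $T(D_i)$ and $T(D_k)$ to this finite family. By additivity of winding numbers, the index of $G-v$ on $\partial B$ is the sum of its indices on the boundaries of these disks. By Lemma~\ref{lem:index}, the index on $\partial B$ is $1$, every term of the sum is nonnegative, and the terms for $i$ and $k$ both equal $1$. This is a contradiction.

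\emph{Step 2: cross-ratios.} The holes are dense and pairwise disjoint, so each $y\in P$ is the limit of a sequence of distinct holes $D_k$. Along such a sequence $D_k'\to g(y)$, and
\[ \frac{\theta_k}{\rho_k}\to\Big|\frac{T'(y)}{T(y)}\Big|=\frac{|p-q|}{|y-p||y-q|}.\]
The corresponding formula holds for $\theta_k'/\rho_k'$. By Step 1,
\[ \lim\frac{\rho_k'}{\rho_k}=\frac{|p-q|\,|g(y)-p'|\,|g(y)-q'|}{|p'-q'|\,|y-p|\,|y-q|}.\]
The left side does not depend on $(i,j)$. Let $D_i\to a$ and $D_j\to b$, where $a,b,y$ are distinct points of $P$. We find that
\[ \frac{|a-b|\,|g(y)-g(a)|\,|g(y)-g(b)|}{|g(a)-g(b)|\,|y-a|\,|y-b|}\]
does not depend on $(a,b)$.

Suppose that $y$ is not a cube root of unity, and take $a,b$ among these roots, which $g$ fixes. It follows that $|g(y)-\zeta|/|y-\zeta|$ has the same value for all three roots $\zeta$. Hence $g(y)$ is either $y$ or the reflection of $y$ in $\partial\D$. Both $y$ and $g(y)$ lie in $\Db$, so $g(y)=y$.
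\end{proof}

\end{document}
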